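# Mapping Class Groups Are Virtually Stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every pure subgroup of finite index in the mapping class group of an orientable surface of finite type has a stable first order theory. This covers the congruence subgroups of level at least 3, and it implies that pure braid groups are stable. The proof replaces quantifier elimination by a geometric criterion for a subgroup of a saturated model to be elementary.

---

Sela proved that free groups and torsion-free hyperbolic groups are stable [Se1]: no first order formula orders arbitrarily long sequences of tuples in such a group. He later showed that free products preserve stability [Se2]. In [Se1] he views stability as a logical counterpart of negative curvature, and leaves open how far it extends. It fails in higher rank, where many lattices interpret the ring of integers [AM].

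Mapping class groups lie between these two classes. They contain flats and direct products, and in general they are not relatively hyperbolic, but their geometry is governed by the hyperbolic curve graphs of subsurfaces. Disarlo, Koberda and de la Nuez González proved that the curve graph is $\omega$-stable [DKN]. In that structure one quantifies over curves. Here we quantify over mapping classes, and prove that every pure subgroup of finite index in a mapping class group is stable (Theorem 7.2). Pure braid groups are then stable as well (Corollary 7.3).

We use purity to exclude torsion on subsurfaces. Stability need not pass to finite extensions (see [HS]), and we do not prove it for the full mapping class group. We use nothing from the solutions of Tarski's problem by Sela or by Kharlampovich and Myasnikov [KM]. For the four-punctured sphere our argument is a different proof that free groups are stable.

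In section 1 we describe a saturated model $M$ of the theory by a chain of actions on real trees, and in section 2 we decompose these trees. In section 3 we define *closed* subgroups of $M$, those that contain every element making two of their geodesics overlap along a definite proportion. We show that equations can be solved in them. In section 4 we construct closed subgroups by amalgamation, and in section 5 we allow negations of Diophantine formulas among the equations. In section 6 we approximate any finite configuration of $M$ inside a *complete* closed subgroup, without creating new overlaps. In section 7 we deduce that complete subgroups are elementary. Stability follows, because two terms of an indiscernible sequence are exchanged by an automorphism of a complete subgroup.

Several ingredients have precedents. Lemma 1.3 is close to the calculus of subsurface words in [DKN]. Lemma 3.4 is a form of the shortening argument of Rips and Sela [RS], and the counting of triangles in Theorem 3.5 follows Dunwoody and Delzant [De]. Adjoining nonstandard powers goes back to Lyndon [Ly]. The generic words and twists of section 6 descend from Merzlyakov's words [Me] and Sela's test sequences.

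## §1. Nonstandard Mapping Classes

Let $S$ be a connected orientable surface of genus $g$ with $p$ punctures, where $3g-3+p>0$.

**Definition 1.1.** A subgroup $G<\mathrm{Mod}(S)$ is *pure* if it fixes the punctures and has the following property. An element of $G$ that preserves a (possibly empty) multicurve preserves each component and each of its sides, and induces on each complementary component either the identity or a class of infinite order.

The classes that fix the punctures and act trivially on $H_1(S;\mathbb Z/m)$, $m\ge3$, form a pure subgroup [Iv, Chapter 1]. In genus zero, so do all the classes that fix the punctures. We fix a pure subgroup $G$ of finite index.

Consider the countable structure that consists of $\mathbb Z$, $\mathbb Q$, $\mathrm{Mod}(S)$, the subsurfaces and their curve graphs. We equip it with the projections, exponentiation, a predicate for $G$, constants for all elements, and Skolem functions. Let $\mathbb M$ be an $\aleph_1$-saturated elementary extension, and let $M$ be the interpretation of $G$ in it. All our statements apply to every such $\mathbb M$. We write $M',M'',\dots$ for the corresponding groups in sufficiently saturated further extensions.

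Objects of the original structure are *standard*, and a number is *finite* if it is bounded by a standard one. We write $s\lesssim t$ if $s/t$ is finite, and $s\ll t$ if $s/t$ is infinitesimal. Two numbers have the same *scale* if $s\lesssim t\lesssim s$.

A *Diophantine formula* is a positive existential formula in the language of groups, with constants from $G$. A *morphism* is a homomorphism that is the identity on $G$. By compactness, a tuple $b$ satisfies all the Diophantine formulas true of $a$ if and only if $a\mapsto b$ extends to a morphism $M\to M'$.

A *domain* is an annulus about a curve, or a complementary component of a multicurve other than a pair of pants. Domains are standard unless we say otherwise, and the annuli about $\partial V$ count as subdomains of $V$. Let $G_V$ and $M_V$ be the groups of elements supported in $V$. By purity, $G_V$ is the centralizer in $G$ of the twists about the curves that do not cross $V$. So membership in $M_V$ is expressed by equations and is preserved by morphisms. For $x$ preserving $V$, its *length* is $|x|=d_V(o,xo)$, where $o$ is a standard vertex of the curve graph of $V$.

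Annuli have *level* $0$. We number the finitely many $G$-orbits of other domains by levels $1,2,\dots$, so that a proper subdomain has a smaller level.

**Definition 1.2.** A subgroup $H<M$ is *graded* if it is generated by $G$ and a family of groups $G_V\le H_V\le M_V$ with the following properties. The family is $G$-equivariant and increasing in $V$. For non-annular $V$, every element of $H_V$ of finite length lies in $\langle G_V,\,H_W:W\subsetneq V\rangle$.

The group $M$ is graded. Indeed, $G_V$ has finitely many orbits of edges in the curve graph of $V$, and a vertex stabilizer is virtually generated by groups $G_W$.

Let $M_{[i]}$ be generated by $G$ and the groups $M_V$ of level at most $i$. A *cut* $K$ consists of a level $i\geq 1$ and a convex subgroup $\mathcal O\ni1$ of $\mathbb Q^*$. The graded group $M_K$ is generated by $M_{[i-1]}$ and the elements $x\in M_V$ with $V$ of level $i$ and $|x|\in\mathcal O$. When $V$ is understood, $M_{\lesssim\lambda}$ and $M_{\ll\lambda}$ are the groups of the two cuts determined by $\lambda$.

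**Lemma 1.3.** *Let $H$ be graded.*

1. *We have $H\cap M_V=H_V$. All relations in $H$ follow from those in $G$ and in the groups $H_V$, the inclusions between these groups, conjugation by $G$, and commutation of elements with disjoint supports.*
2. *For a cut $K$ of level $i$, the group $H\cap M_K$ is generated by $G$ and the groups $H_V\cap M_K$ of level at most $i$. In particular it is graded.*

*Proof.* Using the listed relations, write an element as $m_1\cdots m_kg$ with $g\in G$ and $m_j\in H_{V_j}$. Choose the word so that the numbers of letters of each level, read from the top level down, are lexicographically least. Then every $m_j$ has infinite length, and all subwords are minimal too. Put $w=m_1\cdots m_k$, and consider the nonstandard domains $U_j=m_1\cdots m_{j-1}V_j$. We prove the following by induction on $k$.

(a) The $U_j$ are distinct.

(b) If $w$ carries a standard multicurve to a standard multicurve $\mu$, then $\mu$ crosses no $V_j$.

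Suppose that $U_j=U_l$ with $j<l$. Then $m_{j+1}\cdots m_{l-1}$ carries $V_l$ to $V_j$. By (b) for this subword, each of its letters is supported in $V_j$ or outside it. So $V_l=V_j$, and $m_j,m_l$ can be merged. This contradicts minimality and proves (a).

Fix a standard marking $\nu$. If $x\in M_V$ and $U\not\subset V$, then $d_U(\nu,x\nu)$ is finite. Indeed, either $U$ is disjoint from $V$, or both markings project near $\partial V$ [MM]. Hence, when $U_j$ is contained in no other $U_l$,
$$d_{U_j}(\nu,w\nu)=|m_j|+\text{a finite number}.\tag{1.1}$$
Suppose that $\mu$ crosses some $V_j$. For the first such $j$, it crosses $U_j$. A maximal $U_l$ crossed by $\mu$ then has $d_{U_l}(\nu,w\nu)$ infinite. This is impossible, since both markings project within a finite distance of $\mu$. This proves (b).

If $wg=1$, then (b) gives $k=0$. If $wg\in M_V$, apply (b) to the curves that do not cross $V$ to get $V_j\subset V$ for all $j$. This proves (1). For $x\in M_K$, the distance $d_U(\nu,x\nu)$ is finite at levels above $i$, and lies in $\mathcal O$ at level $i$. So (2) follows from (1.1), applied to the letters of the highest level. ∎

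For non-annular $V$ of level $i$, put
$$P=\mathrm{Stab}_G(V)M_V,\qquad H^V=\mathrm{Stab}_G(V)H_V .$$
Let $K$ have level $i$. By Lemma 1.3, a morphism of $M_K$ amounts to a morphism of $M_{[i-1]}$ and a homomorphism of $P\cap M_K$ that agree on the elements of finite length.

Likewise, we can *split* a finite system of equations over a graded $H<M_K$ along a solution in $M_K$. After a substitution and the addition of unknowns, it follows from two systems. The first is in $M_{[i-1]}$. The second has unknowns in $P$, and its coefficients lie in $H^V$ or are elements of finite length that are words in the unknowns of the first.

Let $N\subset M_{[0]}$ be the kernel of the map from $P$ to the mapping class group of $V$, viewed as a punctured surface. It commutes with $M_V$, and $Tw=N\cap M_V$ consists of boundary multitwists. The group $P/N$ is torsion-free, and it is covered by finitely many standard cosets of $M_V$. So we can quantify over $P$ modulo $N$. The conditions "$x\in N$" and "$x$ is not pseudo-Anosov on $V$" are Diophantine: they say that $x$ commutes with $G_V$, respectively with a power of a twist about some essential curve of $V$.

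A *line group* $L$ is the centralizer in $M_V$ of a pseudo-Anosov element of $M_V$. It has the form $Tw\times a^{\mathbb Z^*}$, and we call $a$ a *generator*. Its normalizer $Z(L)$ in $P$ centralizes it, because $Z(L)/N$ is a nonstandard cyclic group and $Tw$ is central.

For infinite $\lambda$, rescale the curve graph of $V$ by $1/\lambda$. The points at finite distance from $o$, modulo infinitesimal distances, form a complete real tree $T_\lambda$. The group $P_\lambda=\{x\in P:|x|\lesssim\lambda\}$ acts on it, and $M_V\cap P_\lambda$ is already transitive. The stabilizer of $o$ is $P^0_\lambda=\{x:|x|\ll\lambda\}$.

A *periodic line* is the axis in $T_\lambda$ of a line group $L$ whose generator has translation length $\ll\lambda$. The group $Z(L)\cap P_\lambda$ acts on it transitively, by translations. Arcs are always non-degenerate, and an arc is *periodic* if it lies in a periodic line. An element $x$ is an *overlap* of two subtrees $Y,Y'$ *along* an arc $I$ if $I\subset Y\cap xY'$.

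The action on the curve graph is acylindrical [Bo]. We use the following standard consequence (cf. [GH, §4]). Suppose that $x\in P_\lambda\setminus N$ moves the endpoints of an arc by at most $\epsilon$, and that $\epsilon$ is less than a fixed small fraction of the length of the arc. Then $x$ is pseudo-Anosov, and the arc lies on its axis, apart from end segments of length at most $\epsilon$. Any two such elements commute modulo $N$.

**Lemma 1.4.**

1. *Distinct periodic lines share at most one point. The pointwise stabilizer of a non-periodic arc is $N$.*
2. *If elements outside $N$ move the endpoints of an arc by arbitrarily small amounts, then the arc is periodic.*
3. *Let $E\prec\mathbb M$ contain $x,y\in P_\lambda$. A periodic line that meets $[o,xo]$ in an arc has a generator in $E$. An overlap of $[o,xo]$ and $[o,yo]$ along a non-periodic arc lies in $E$ modulo $N$.*

*Proof.* Part (1) is immediate. The elements in (2) lie in a single $Z(L)$, whose generator must have translation length $\ll\lambda$. For (3), $E$ contains elements that induce arbitrarily small translations of the periodic arc, and these determine $L$. It also contains elements that approximate the given overlap arbitrarily well on the non-periodic arc. By (2), one of them equals it modulo $N$. ∎

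## §2. Pieces of the Limit Trees

In this section $V$ and $\lambda$ are fixed. We need two known theorems. The first applies because, modulo $N$, tripods and unstable arcs of $T_\lambda$ have trivial stabilizers.

**Theorem 2.1** ([Gu, Theorem 5.1]). *Let $\Gamma<P_\lambda/N$ be finitely generated and not elliptic. Suppose that it has no free splitting relative to a given finite family of elliptic subgroups. Then its minimal subtree is a graph of actions in which every vertex action is simplicial, or an action on a line with dense orbits, or dual to an arational measured lamination on a compact hyperbolic surface.*

**Theorem 2.2** ([Ho, Theorem 5.3]). *Let $\Gamma=\Gamma_1*\cdots*\Gamma_k*F_n$ be countable. Let it act minimally on a real tree $T$ with trivial arc stabilizers, so that each $\Gamma_j$ is elliptic. Then the length function of $T$ is a limit of those of simplicial $\Gamma$-trees that have trivial edge stabilizers, have each $\Gamma_j$ elliptic, and admit equivariant $1$-Lipschitz maps to $T$.*

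The lines in Theorem 2.1 are periodic, by Lemma 1.4. A *surface tree* is the closure of a subtree of $T_\lambda$ on which a surface group $\Pi<P_\lambda/N$ acts as in the third alternative. Such an action is *indecomposable* [Gu]: every arc is covered by a chain of translates of any other arc, in which consecutive translates share arcs. In particular, a surface tree contains no periodic arc.

A *family of pieces* is a $P_\lambda$-invariant family of closed non-degenerate subtrees, any two of which share at most one point.

**Lemma 2.3.** *The periodic lines and the surface trees form a family of pieces. The stabilizer of a surface tree, modulo $N$, is itself a surface group acting as in Theorem 2.1.*

*Proof.* Suppose that the trees of $\Pi$ and $\Pi'$ share an arc $I$. There are finite subsets of $\Pi$ and of $\Pi'$ such that every point of $I$ is moved into $I$ by at least two non-trivial elements of each.

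Suppose that $\Gamma=\langle\Pi,\Pi'\rangle$ is the free product. Then every point of $I$ is moved into $I$ by $2^n$ distinct alternating words of length $n$. Its images lie in a ball of radius $n$ in an orbit of a finitely generated group of isometries of $\mathbb R$, so they are only polynomially many. Hence every point of $I$ has a non-trivial stabilizer in the countable group $\Gamma$. Some non-trivial element then fixes a subarc of $I$, a contradiction.

Each of $\Pi,\Pi'$ is freely indecomposable relative to its boundary subgroups, and therefore so is $\Gamma$. By Theorem 2.1 and indecomposability, both trees lie in one vertex tree of surface type. Both groups have finite index in its vertex group, since a finitely generated subgroup of infinite index splits freely relative to its peripheral subgroups [Sc]. So the two trees coincide.

In particular, the stabilizer of the tree commensurates $\Pi$. Hence its finitely generated subgroups that contain $\Pi$ are freely indecomposable relative to the boundary subgroups. They are therefore surface groups, in which $\Pi$ has index at most $|\chi(\Pi)|$. ∎

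Let $\mathcal Y$ be a family of pieces. An element $x$ *crosses* $Y\in\mathcal Y$ if $[o,xo]\cap Y$ is an arc. Let $P_{\mathcal Y}$ be the group of those $x$ for which $[o,xo]$ is a finite, possibly empty, union of such arcs.

Choose representatives $Y_s$ of the orbits of pieces, with stabilizers $Q_s$. For each $s$ choose *frames* $f\in M_V$, so that the points $fo$ represent the $Q_s$-orbits in $Y_s$. The elements $f^{-1}qf'$, for $q\in Q_s$ and frames $f,f'$ of $Y_s$, are *transitions*. The group $P_{\mathcal Y}$ is a graph of groups with vertex groups $P_\lambda^0$ and the $Q_s$, and with an edge for each frame. So a homomorphism of $P_{\mathcal Y}$ is defined by a homomorphism $r$ of $P^0_\lambda$, homomorphisms $\rho_s$ of the $Q_s$, and elements $\bar f$, provided that
$$\bar f^{-1}\rho_s(q)\bar f=r(f^{-1}qf)\qquad\text{whenever } q\in Q_s \text{ fixes } fo.\tag{2.1}$$
It sends $f^{-1}qf'$ to $\bar f^{-1}\rho_s(q)\bar f'$.

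**Lemma 2.4.** *Suppose that such data take values in $M'$, and that $r$ extends to a homomorphism $r:P_\lambda\to M'$. Then there is a homomorphism $h:P_\lambda\to M''$ that has the above values on transitions, and equals $r$ on the elements that cross no piece.*

*Proof.* Let $Y=gY_s$. For a point $p=gqfo$ of $Y$, put $c(p)=r(gqf)\bar f^{-1}\rho_s(q)^{-1}$. This is well defined by (2.1). The cocycle $\kappa_Y(p,p')=c(p)c(p')^{-1}$ does not depend on $g$, and it satisfies $\kappa_{xY}(xp,xp')=r(x)\kappa_Y(p,p')r(x)^{-1}$.

By compactness it suffices to treat finitely many elements and relations $xy=z$. A piece that crosses one side of the tripod of such a relation crosses another side, and we call these crossings *linked*. Linked crossings have equal lengths, except for at most one piece in each tripod. So the lengths in a class of linked crossings are bounded below. The crossings of a segment have disjoint interiors, so each class is finite.

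Mark the classes of the crossings of the transitions in our finite set. Put
$$h(x)=\kappa_{Y^1}(p_1,p_1')\cdots\kappa_{Y^k}(p_k,p'_k)\,r(x),$$
where $[p_j,p_j']\subset Y^j$ are the marked crossings of $x$, in their order. The cocycle identity on each tripod gives $h(x)h(y)=h(z)$, and $h$ has the required values. ∎

Let $F$ be free on finitely many letters $t$, with assigned values $X_t\in M_V$ of scale $\lambda$. Put $\hat H=P_{\mathcal Y}*_N(N\times F)$. This group acts on a tree $\hat T$, which consists of copies of the tree spanned by $P_{\mathcal Y}o$, joined by translates of edges $[o,to]$ of length $d(o,X_to)$. The substitution $t\mapsto X_t$ gives a homomorphism $\pi:\hat H\to P_\lambda$ and an equivariant $1$-Lipschitz map $\hat T\to T_\lambda$.

**Proposition 2.5.** *Suppose that every periodic line and every surface tree lies in a piece of $\mathcal Y$. Let $x_1,\dots,x_n\in P_\lambda$ satisfy finitely many given relations, and let $\delta>0$. Then there are a group $\hat H$ as above and lifts $\hat x_j\in\hat H$ that satisfy these relations, such that $d(o,\hat x_jo)\le d(o,x_jo)+\delta$, and $\hat x_j=x_j$ whenever $x_j\in P_{\mathcal Y}$.*

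*Proof.* Triangulate the relations, and subdivide the $x_j$ that lie in $P_{\mathcal Y}$ into transitions. Map the universal cover of the presentation complex equivariantly to $T_\lambda$, collapsing triangles to tripods. The point preimages foliate the complex. By Imanishi's theorem ([GLP, §3], [BF, §4]), finitely many compact parts of leaves, which include the vertices, cut it into finitely many components of two kinds. A component is either a product family of compact leaves, or it is *minimal*, with dense leaves.

Choose base points in the cut locus, and elements of $P_\lambda$ that carry $o$ to their images. The fundamental groupoid then maps to $P_\lambda$, and paths in the cut locus map to $P^0_\lambda<\hat H$. By van Kampen's theorem, it suffices to lift this map on each component, keeping its values on the frontier.

If a component maps into a piece, its paths already map to $P_{\mathcal Y}$, and we keep these values. This accounts for the last assertion. In any other product family the loops in leaves map to $N$, by Lemma 1.4. We lift a transversal to a new letter times a standard element.

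Consider a minimal component. The points that have a small transversal mapping into a piece form an open saturated set, and the piece is locally constant. So we may assume that the image tree of the component meets no piece in an arc. Its group $\Gamma<P_\lambda/N$ then has trivial arc stabilizers. Take the Grushko decomposition of $\Gamma$ relative to the groups of the frontier components. By Theorem 2.1, all its factors other than the free one are elliptic.

For each frontier component with trivial group, add an auxiliary free factor $\mathbb Z$ that fixes its image point. Now apply Theorem 2.2. Distances between the fixed points of the factors are determined by the length function. So we obtain a simplicial $\Gamma$-tree with trivial edge stabilizers and a $1$-Lipschitz map to $T_\lambda$, in which the frontier points lift equivariantly and the finitely many relevant distances are nearly unchanged. Its vertex groups are elliptic in $T_\lambda$, so they lift to conjugates of $P^0_\lambda$. We assign a new letter to each orbit of edges that is used and is not collapsed.

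Each $x_j$ passes through components finitely many times, so the total error can be made less than $\delta$. ∎

We shall substitute generic words for the letters. Choose standard pseudo-Anosov elements $a_1,\dots,a_n\in G_V$ whose line groups are pairwise non-conjugate. Put
$$\tau_n=a_1^{k_1}\cdots a_n^{k_n},\tag{2.2}$$
where each factor has length $\ell/n$ in $T_\lambda$. A self-overlap of $[o,\tau_no]$ that is longer than $2\ell/n$ preserves two different periodic lines, so it lies in $N$. By saturation, there are $\tau\in M_V$ of any length $\ell>0$ for which the translates of $[o,\tau o]$ form a family of pieces with stabilizer $N$. We can choose several such segments with no mutual overlaps. They cannot overlap periodic lines or surface trees, since every arc of these has self-overlaps outside $N$.

## §3. Closed Subgroups and Equations

For a graded $H$, let $T_\lambda(H)$ be the subtree spanned by $(H\cap P_\lambda)o$. An element $x\in P$ is *reduced* if it has finite length or is hyperbolic in $T_{|x|}$. Equivalently, $|x|\lesssim1+\|x\|$, where $\|x\|$ is its translation length.

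**Definition 3.1.** A graded subgroup $D\supset M_{[0]}$ is *closed* if the following hold for all $V$ and $\lambda$.

- (C1) Every overlap of $T_\lambda(D)$ with itself lies in $D$.
- (C2) Every element of $D^V$ is conjugate in $D^V$ to a reduced element.

The groups $M_K$ are closed.

**Lemma 3.2.** *Let $D$ be closed, let $\Delta\subset D^V$ be finite, and put $\lambda(\Delta)=1+\min_v\max_{x\in\Delta}d_V(v,xv)$. There is $d\in D^V$ such that $|d|\lesssim1+\max_\Delta|x|$, and $|d^{-1}xd|\lesssim\lambda(\Delta)$ for all $x\in\Delta$. Consequently $D\cap M_K$ is closed for every cut $K$.*

*Proof.* We may assume that there is $x\in\Delta\setminus N$, and after a conjugation that $x$ is reduced. Let $v$ attain the minimum, and suppose that $\mu=d_V(o,v)\gg\lambda(\Delta)$. Then $x$ fixes $[o,v]\subset T_\mu$, so this arc is periodic and $x\in Z(L)$ for its line group $L$.

If $\Delta\subset Z(L)$, no further conjugation is needed. Otherwise some $y\in\Delta$ has $[o,v]\subset[o,yo]$. By (C1), $D$ then contains $Z(L)\cap P_\mu$, and some element $d$ of this group satisfies $d_V(do,v)\lesssim\lambda(\Delta)$.

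Finally, if the total conjugator $d$ is too long, then $\Delta$ fixes the arc $[o,do]$ in $T_{|d|}$. We shorten $d$ in the same way, by an element of $D$ that translates along this periodic arc. ∎

**Lemma 3.3.** *If $D$ is closed, then so is $H=\langle D,M_K\rangle$. Morphisms of $D$ and of $M_K$ that agree on $D\cap M_K$ extend to $H$.*

*Proof.* We define $H_V$ by induction on the level. Below the level of $K$ it is $M_V$. At the level of $K$ put $R=P\cap M_K$, and above it put $R=\langle\mathrm{Stab}_G(V),H_W:W\subsetneq V\rangle$. Let $H^V=\langle D^V,R\rangle$. The elements of $D^V\setminus R$ have a larger scale than all the elements of $R$.

Consider an alternating word in $D^V\setminus R$ and $R\setminus D^V$ that contains a letter of the first kind. Let $\mu$ be the largest scale of a letter. We claim that the path of the word in $T_\mu$ is a geodesic. Otherwise the subword $u$ between two consecutive letters of scale $\mu$ is an overlap of $T_\mu(D)$. Then $u\in D$ by (C1), and this gives a shorter alternating word that is trivial, contradicting induction on the length.

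So $H^V$ is the amalgamated product of $D^V$ and $R$, and its elements of finite length lie in $R$. Its trees above the scales of $R$ are unions of translates of the trees of $D$, which gives (C1). Cyclic reduction gives (C2). Lemma 1.3 gives the extension of morphisms. ∎

**Lemma 3.4.** *Let $z\in P^n$ have infinite scale $\mu$, and let it solve a finite system of equations with coefficients in $P^0_\mu$. Then there is a solution $z'$ with $z_j'\in z_jM_V$ and $\sum|z_j'|<\sum|z_j|$. Moreover, some morphism $M_{\lesssim\mu}\to M'$ fixes $M_{\ll\mu}$ and sends $z'$ to $z$.*

*Proof.* Apply Proposition 2.5 to the family of Lemma 2.3. The lifts $\hat z_j$ are words in $P^0_\mu$, finitely many transitions, and letters. We define a homomorphism of $\hat H$ that fixes $P_\mu^0$ and makes these transitions and letters arbitrarily short in $T_\mu$. We send the letters to short generic segments $\tau_t$. On each $Q=Q_s$ we use an automorphism $\beta$, and we replace each frame $f$ by $c_ff$ with $c_f\in Q\cap M_V$.

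For a periodic line, $Q=Q^0\times\mathbb R$. Here $Q^0$ fixes the line pointwise, and $\mathbb R$ is embedded in the divisible part of the line group. Let $\beta$ fix $Q^0$ and multiply $\mathbb R$ by a small positive number, and let $c_f=1$.

For a surface tree with group $\Pi=Q/N$ we use [RS, §5]. There are a point $y$ and automorphisms $\beta_n$ of $\Pi$, induced by homeomorphisms, such that $d(y,\beta_n(q)y)\to0$ for every $q$. After passing to a subsequence and composing with a fixed automorphism, we may assume that they are products of Dehn twists.

Let $\tilde\Pi$ be the preimage of $\Pi$ in the group of all nonstandard mapping classes supported in $V$. This is a central extension, and it commutes with $N$. So each $\beta_n$ lifts to an automorphism of $Q\tilde\Pi$, which is conjugation by an element of $\tilde\Pi$ on each point stabilizer. Let $G_0<G$ be normal and of finite index in $\mathrm{Mod}(S)$. Along a subsequence, the lifts and their boundary conjugators are constant modulo $G_0^*$. Replace $\beta_n$ by $\beta_n\beta_1^{-1}$. Then $\beta_n$ preserves $Q$ and its $M_V$-cosets, and the conjugators lie in $M_V$.

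Take $\beta=\beta_n$ with $n$ large. For a frame at a point fixed by a boundary subgroup, let $c_f$ be the conjugator. Then $c_ffo$ is close to $y$. For the other frames in use, choose $c_f$ with the same property, using the density of orbits.

The image $z'$ of $\hat z$ is the required solution. For the last assertion, apply Lemma 2.4 to the pieces $Y_s$ and $[o,\tau_to]$. Take $r=\mathrm{id}$ and the automorphisms $\beta^{-1}$, and send the frames $c_ff$ and $\tau_t$ to $f$ and $X_t$. ∎

**Theorem 3.5.** *A finite system of equations over a closed subgroup $D$ that has a solution in $M$ has a solution in $D$.*

*Proof.* We pass from a solution in $\langle D,M_{[i]}\rangle$ to one in $\langle D,M_{[i-1]}\rangle$. By Lemma 3.3 and compactness, the system follows from finitely many equations over $D\cap M_{[i]}$ on a tuple from $M_{[i]}$. Split these equations, keep the lower unknowns fixed, and replace $D$ by the closed group $\langle D,M_{[i-1]}\rangle$. We must show that a system over $D^V$ with a solution in $P$ has one in $D^V$, when $D^V$ contains all the elements of finite length.

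We may assume that each equation contains at most three occurrences of unknowns. Equations with three occurrences are *triangles*, and those with two are *bigons*. We use induction on the number of triangles, and then on the number of unknowns. Whenever the value of an unknown lies in $D$, we substitute it and apply induction.

Form a graph whose vertices are the two ends of each unknown. Each cyclic subword $z_1dz_2$ of an equation, where $z_1,z_2$ are unknowns or their inverses, is a *corner*. It contributes an edge labelled $d$, from the terminal end of $z_1$ to the initial end of $z_2$. By substitutions $z\mapsto d'zd''$ with $d',d''\in D^V$, we make the labels on a maximal forest trivial. By Lemma 3.2, we can also arrange that the set $\Delta$ of labels in each component has lengths $\lesssim\lambda(\Delta)$. Let $\lambda$ be the largest $\lambda(\Delta)$.

Choose a shortest solution in the $M_V$-cosets of the given one. By Lemma 3.4 its length is $\lesssim\lambda$. We are done if $\lambda$ is finite, so assume that it is infinite, and that no unknown has its value in $D$.

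By (C1), the translates of the closure $Y_0$ of $T_\lambda(D)$ form a family of pieces, and the stabilizer of $Y_0$ is $D\cap P_\lambda$. A piece $Y$ *separates* two other pieces if their nearest point projections to $Y$ differ. It then meets the bridge between them in an arc. An unknown $z$ determines the bridge from $Y_0$ to $zY_0$, and a triangle determines three pieces joined by three bridges.

There is a corner $z_1dz_2$ at which $Y_0$ separates $z_1^{-1}Y_0$ from $dz_2Y_0$. Otherwise the projections would give a fixed point in $T_\lambda$ for every $\Delta$, contrary to the choice of $\lambda$. In a bigon these two pieces coincide, so the corner belongs to a triangle.

Mark this crossing of the opposite bridge of the triangle, and all the crossings linked to it through the equations. As in Lemma 2.4, there are finitely many. Suppose that $Y_0=g_0Y_0,\dots,g_kY_0=zY_0$ are the end pieces and the marked pieces of $z$, in their order, with $g_0=1$ and $g_k=z$. Replace $z$ by a product of new unknowns, with values $g_j^{-1}g_{j+1}$.

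Each bigon is now a consequence of bigons. In a triangle, the marked pieces that separate one vertex from both of the others form a common initial sequence on two sides, and these give bigons. What remains is at most one triangle. No triangle remains if a vertex piece is marked on the opposite side. So the number of triangles has dropped. ∎

## §4. Amalgams

A *line of* a graded group $B$ is a line group $L$ with $L\cap B\not\subset Tw$. It is *reduced* if its generator is. Let $T^+_\lambda(B)$ be the union of $T_\lambda(B)$ and the periodic axes of the lines of $B$.

**Definition 4.1.** A graded group $B$ is *admissible* if it satisfies (C2) and the following conditions.

- (A1) Systems of equations over $B$ that are solvable in $M$ are solvable in $B$, and every line of $B$ has a generator in $B$.
- (A2) Overlaps of $T_\lambda(B)$ with itself along non-periodic arcs lie in $BN$. Every periodic arc of $T_\lambda(B)$ lies on the axis of a line of $B$.
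- (A3) Let $x\in B^V$, and let each of $L,L'$ be trivial or a reduced line of $B$. Then $(L\cap B)x(L'\cap B)$ contains a *tight* element $y$. This means that in $T_{|y|}$, the segment $[o,yo]$ meets the axis of $L$ only at $o$, and $[o,y^{-1}o]$ meets the axis of $L'$ only at $o$. Each condition is imposed only when $|y|$ is infinite and the generator in question has length $\ll|y|$.

We call $B$ *dense* if the orbit of $o$ is dense in every $T_\lambda(B)$. A group is *complete* if it is closed, dense, and contains all its lines.

**Lemma 4.2.** *If $E\prec\mathbb M$, then $E\cap M$ is admissible and dense. A closed group is admissible, and each of its finite subsets lies in a countable admissible subgroup of it.*

*Proof.* For $E$, use Lemma 1.4, and obtain (A3) by minimizing the length.

Let $D$ be closed. Equations are covered by Theorem 3.5, and (A2) follows from (C1). Suppose that $D$ contains a reduced element of $a^nTw$, where $a$ is a generator. Then $D$ contains a generator, by (C1) if $n$ is infinite and by Theorem 3.5 otherwise. If $x$ is not tight on one side, then by (C1) the group $D$ contains all the elements of that line of length $\lesssim|x|$. Minimize the length on that side. If the result is not tight on the other side, minimize on both.

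The last assertion follows by closing under countably many choices. ∎

We treat two situations together.

- **(I)** $A=B=C$ is an admissible group.
- **(II)** $(c_i)$ is an indiscernible sequence of tuples from $M$, in the full language of $\mathbb M$. It is indexed by $I_-<1<2<I_+$, where $I_\pm$ are copies of $\mathbb Q$. The group $A$ is the intersection of $M$ with the Skolem hull of the $c_i$ with $i\in I_\pm$. The groups $B$ and $C$ are defined in the same way, after adding $c_1$ and $c_2$ respectively.

In (II), an element $y$ of $B$ or $C$ is a definable function of $c_1$ or $c_2$, with finitely many parameters $c_j$, $j\in I_\pm$. An index is *near* if none of these $j$ separates it from $1$ and $2$. For near $i$, we write $y(i)$ for the value of the function at $c_i$. All indices below are near for the elements under discussion. Note that $y(i)\in A$ for $i\in I_\pm$. If $b(1)=c(2)$, then $b(1)=c(l)$ for $l\in I_+$. Hence $B\cap C=A$.

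**Lemma 4.3.** *Let $X,X'\in\{A,B,C\}$. All equalities are modulo $N$.*

1. *An overlap $u$ of $T^+_\lambda(X)$ and $T_\lambda^+(X')$ along an arc has the form $u=bzc$, with $b\in X^V$ and $c\in X'^V$. If the arc is not periodic, then $z=1$. Otherwise $z\in L'$, where $L'$ is a reduced line of $X\cap X'$ and the arc lies on the axis of $bL'b^{-1}$.*
2. *Let $L$ be a line of $X\cap X'$. Suppose that $j\in L$ has the form $bzc$ as in (1), with $z=1$ or with $bL'b^{-1}\ne L$. Then $j\in(L\cap X)(L\cap X')$.*
3. *In (II), let $e\in B^V\cup C^V$. Each of the sets $A^VeA^V$, $A^Ve$, $eA^V$ and $\{geg^{-1}:g\in A^V\}$ contains an element $x$ for which $1+|x|$ has the least scale.*

*Proof.* (1) If one of $X,X'$ contains the other, use (A2), (C2), and the fact that conjugate lines of an admissible group are conjugate in it, by (A1).

Let $X=B$ and $X'=C$. If a line $L_1(1)$ is conjugate to $L_2(2)$, then both are conjugate to the line $L_2(l)$ of $A$, for $l\in I_+$. This settles the periodic case. By Lemma 1.4, an overlap along a non-periodic arc is a definable function $u(1,2)$. For $k\in I_-$ and $l\in I_+$, the element $u(1,l)u(k,l)^{-1}u(k,2)\in BC$ induces the same map on the arc, by indiscernibility. So it equals $u$.

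(2) Given $b$ and $c$, the pair $(j,z)$ is unique, since distinct line groups meet in $Tw$. So (A1) applies if one of $X,X'$ contains the other. If $X=B$ and $X'=C$, there is a solution $j_1=bz_1c(l)$ in $B$, for $l\in I_+$. Then $j_1^{-1}j=c(l)^{-1}(z_1^{-1}z)c$ is an equation of the same kind over $C$. Hence $j_1^{-1}j\in C$.

(3) Let $e\in B^V$; the other case is symmetric. For $g=(g_1,g_2)$, put $\sigma(g,i)=1+|g_1e(i)g_2|$. For a triple $\bar k$ of distinct indices, let $\sigma(g,\bar k)$ be the maximum over its entries. We first show that for all $g,g'$,
$$\sigma(g,i)\lesssim r:=\max\{\sigma(g',i),\ \sigma(g',\bar k),\ \sigma(g,\bar k)\}.\tag{4.1}$$
After multiplying $e$ on both sides, we may assume that $g'=(1,1)$. Put $x_j=e(j)e(k_1)^{-1}$. It suffices to show that $x_i$ moves $g_1^{-1}o$ by $\lesssim r$. This is clear if $|g_1|\lesssim r$, or if $e(j)$ is constant modulo $N$. Otherwise $x_{k_2}$ and $x_{k_3}$ fix the arc $[o,g_1^{-1}o]$ in $T_{|g_1|}$. So they are commuting pseudo-Anosov elements, and both points are at distance $\lesssim r$ from their axis. By indiscernibility, $x_i$ commutes with them. Since $|x_i|\lesssim r$, we get (4.1).

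For a triple $\bar k$ in $I_-$ or in $I_+$, let $g(\bar k)\in A\times A$ be a definable choice of a pair of the allowed form that minimizes $\sigma(g,\bar k)$. Put $t(\bar k,i)=\sigma(g(\bar k),i)$.

Let $g'$ be any allowed pair from $A$. The function $\sigma(g',i)$ is monotone in near $i$. So on one of the two sides, (4.1) gives $t(\bar k,1)\lesssim\sigma(g',1)$ for all near $\bar k$. By symmetry, assume that $t(\bar k,1)\le t(\bar l,1)$ for $\bar k\subset I_-$ and $\bar l\subset I_+$. Then any $g(\bar k)$ with $\bar k\subset I_-$ has the least scale, unless
$$t(\bar k',i)\ll t(\bar k,i)\quad\text{for all }\bar k<\bar k'<i .$$
Suppose that this holds. For $\bar k<\bar k'<\bar m<i$, inequality (4.1) gives $t(\bar k,i)\lesssim t(\bar k,\bar m)$. So the scale of $t(\bar k,i)$ does not increase with $i$. Applying (4.1) to $g(\bar l)$ and $g(\bar k')$, we get $t(\bar l,1)\lesssim t(\bar k',1)\ll t(\bar k,1)$, a contradiction. ∎

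Let $F$ be generated by $B$, $C$, $M_{[0]}$, and all the lines of $B$ and of $C$. In (I) we write $F=B^+$.

**Proposition 4.4.**

1. *The group $F$ is closed, and $T_\lambda(F)$ is covered by the $F$-translates of $T^+_\lambda(B)$ and $T^+_\lambda(C)$.*
2. *The group $F\cap M_K$ is generated by $M_{[0]}$ and the intersections of $M_K$ with $B$, $C$ and their reduced lines.*
3. *Choose a representative $L$ of each conjugacy class of lines of $B$ or $C$, taking a line of $A$ when possible. Suppose that we are given morphisms of $B$, $C$ and $M_{[0]}$, and homomorphisms from the representatives $L$ to line groups of $M'$, all agreeing on intersections. Then they extend to a morphism of $F$.*

*Proof.* Call a relation *formal* if it follows from the following:

- the relations in $B$, $C$, $M_{[0]}$ and the lines, and the identification of their common elements;
- conjugation of the lines of $B$ by $G$ and $B^V$, and likewise for $C$;
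- commutation of elements with disjoint supports.

The data in (3) respect formal relations. Indeed, the normalizer of a line centralizes it, and conjugate lines of $B$ and $C$ are conjugate, within these groups, to a line of $A$. So for (3) we must show that all relations are formal.

We use induction on the level of $V$, and compute modulo $N$. Let $R=\langle\mathrm{Stab}_G(V),F_W:W\subsetneq V\rangle$. Its relations are formal, by induction and Lemma 1.3. Let $F^V$ be generated by $R$, $B^V$, $C^V$ and the lines of $B$ and $C$ in $V$.

A *word* is a linear or cyclic sequence of *letters* separated by *joints*. Each letter belongs to an assigned *side*, which is $B$, $C$ or $R$. (In (I) the sides are $B$ and $R$.) There are two kinds of joints.

- A *line joint* is an element of a reduced line of both adjacent sides, neither of which is $R$.
- A *plain joint* is an element of $A^V$ if the adjacent sides are $B$ and $C$, and is trivial otherwise.

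We *prepare* a word by formal moves that do not increase the number of joints. If a line joint between sides $X,X'$ lies in $(L\cap X)(L\cap X')$, absorb it in its neighbours, leaving a plain joint. Merge equal sides across plain joints. Every remaining line joint has an infinite exponent, so it has a larger scale than its generator.

Next, consider a letter $y$ that is adjacent to plain joints between $B$ and $C$. Multiply it on these sides by elements of $A$, compensating in the joints, so that its scale is least. If it has a line joint with generator $a$ on its right, minimize the scale of $yay^{-1}$ instead, and symmetrically on the left. This is possible by Lemma 4.3(3). Finally, make every letter tight for its line joints, by (A3).

Suppose that the largest scale $\mu$ of a letter or joint of a prepared word is infinite, and call the items of that scale *large*. A *run* is a maximal string of consecutive items that begins and ends with large items, and all of whose letters are large.

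*Step 1: a run has positive length in $T_\mu$.* This is clear for a single joint. For a large letter $y$, let $\alpha$ be the part of its segment that it shares with the path of the preceding joint and letter. Define $\beta$ in the same way on the other side. We show that $\alpha\cup\beta$ is not the whole segment.

Suppose that the preceding joint is a line joint $j\in L$. We claim that $\alpha$ is a point. By tightness, this could fail only if $j$ is not large and is an overlap of the two adjacent letters, along an arc that does not lie on the axis of $L$. Parts (1) and (2) of Lemma 4.3 would then show that $j$ had been absorbed. The same applies to $\beta$.

So only plain joints contribute. Let $y\in B$, and suppose that $\alpha\cup\beta$ is its whole segment. Replace the index $2$ in its neighbours from $C$ by an index in $I_+$. This preserves all ratios of lengths, so $\alpha$ and $y^{-1}\beta$ lie in $T_\mu(A)$. For near $k\in I_-$, the element $y(k)\in A$ has the same two segments. The far endpoint of $\alpha$ is therefore $go$ for some $g\in A^V$, and $y\,y(k)^{-1}$ fixes it. So $g^{-1}y\,(y(k)^{-1}g)$ has length $\ll\mu$. If $\alpha$ or $\beta$ is a point, multiplication by $y(k)^{-1}$ on one side suffices. In every case this contradicts the preparation. The case $y\in C$ is symmetric.

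Choose a point outside $\alpha\cup\beta$ on each large letter. These points lie on the geodesic of the run, in their order.

*Step 2: backtracking between runs.* Let $u$ be the subword between two consecutive runs. If a run ends in a plain joint preceded by a large letter, absorb the joint in that letter, leaving a trivial joint in $u$. Do the same at the start of the next run.

Let $X$ be the side of the last item of the first run, if that item is a letter. If it is a joint, let $X$ be the intersection of its two adjacent sides. Define $X'$ in the same way for the second run. If the runs backtrack, then $u$ is an overlap of $T_\mu^+(X)$ and $T_\mu^+(X')$. So $u=bzc$ as in Lemma 4.3(1).

Substitute this expression. An end joint in a line lies in $bL'b^{-1}$ or $c^{-1}L'c$, so it can be merged with $z$. An end joint in $A$ is absorbed, together with $b$ or $c$, in the next letter. Since $u$ contains a letter, at least two joints have been replaced by one. Moreover, if $u$ contains $m$ joints, the identity $u=bzc$ is a cyclic word with $m+1$ joints.

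*Step 3: conclusion.* Consider a prepared cyclic word with $k$ joints that represents $1$. If all its items have finite length, it is formally a word in $R$. Otherwise, by Step 1, it has at least two runs, and two consecutive runs backtrack. A letter in another gap between runs has two joints outside $u$, so $m+1<k$. By induction on $k$, both $u=bzc$ and the shortened relation are formal.

Now write an element as a prepared word with the fewest joints. By Step 2 its runs do not backtrack, so its length has the scale of its largest item. Hence the elements of finite length lie in $R$, and $F$ is graded. Together with Lemma 1.3, this also gives (2), (3) and the description of $T_\lambda(F)$. Condition (C1) follows from Lemma 4.3(1).

For (C2), apply the same argument to a cyclic word with the fewest joints in a conjugacy class. Step 2 also shortens a word in which a run backtracks on its own translate. (If that run is a single line joint, then $u$ would translate its axis, so there is no backtracking.) Thus the word has finite length, or is hyperbolic at its own scale, or is a single letter. In the last case use (C2) for its side. ∎

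The group $\mathbb Z^*$ is pure-injective. It is the sum of $\hat{\mathbb Z}$ and a rational vector space of uncountable dimension. So homomorphisms from pure subgroups to twist groups or line groups extend. Also, an isomorphism between countable pure subgroups of $\mathbb Z^*$ that contain $1$ extends to their pure-injective hulls, and then to an automorphism.

**Corollary 4.5.**

1. *A bijective morphism between countable dense admissible groups extends to an isomorphism between complete subgroups.*
2. *In (II), some complete subgroup has an automorphism that exchanges $c_1$ and $c_2$.*

*Proof.* In (2), start from the isomorphism $B\to C$ over $A$ given by $y(1)\mapsto y(2)$, and from its inverse.

In both cases, extend the map first to the twist groups, $G$-equivariantly, and so to $M_{[0]}$. For a representative line $L$, the map is then defined on $Tw(L\cap B)(L\cap C)$. In (II) it is well defined there, because $bc\in Tw$ implies $b\,c(l)\in Tw$ for $l\in I_+$. By (A1), this subgroup is pure and contains a generator. It is countable modulo $Tw$, so the map extends to an isomorphism of line groups. Proposition 4.4(3), applied to these data and to their inverses, extends the map to $F$.

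By Proposition 4.4(1), a line of $F$ is either contained in $F$, or meets it in $Tw\times a^{\mathbb Z}$. So we can repeat the extension along $F\subset F^+\subset F^{++}\subset\cdots$. All these groups are closed and dense, and their union is complete. ∎

## §5. Negations of Diophantine Formulas

**Lemma 5.1.** *Let $D$ be closed, let $K$ be a cut, and let $\psi(z)$ be Diophantine over $D$. Restrict each $z_j$ to a standard coset of a group $M_{V_j}$ whose level is at most that of $K$. Then there is a Diophantine formula $\psi'$ over $D\cap M_K$ that implies $\psi$, and is equivalent to it for $z$ in $M_K$.*

*Proof.* Choose a countable admissible $B\subset D$ that contains the parameters. Enlarge the convex subgroup of $K$ as far as possible without changing $B\cap M_K$. The tuples $z$ in $M_K$ are then defined by countably many formulas.

Let $z$ in $M_K$ satisfy $\psi$. It has witnesses in the closed group $\langle B^+,M_K\rangle$, by Theorem 3.5. Let $z'$ satisfy all the Diophantine formulas over $B\cap M_K$ that are true of $z$. Then there is a morphism $r:M_K\to M'$ that fixes $B\cap M_K$ and sends $z$ to $z'$.

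Let $L$ be a reduced representative line of $B$. The identity on $L\cap B$ and the map $r$ on $L\cap M_K$ define a homomorphism on a pure subgroup of $L$, and we extend it to $L$. Proposition 4.4(3) gives a morphism of $B^+$ that fixes $B$. By (A3), conjugate reduced lines of $B$ with generators in $M_K$ are conjugate in $B\cap M_K$. So by Proposition 4.4(2), this morphism agrees with $r$ on $B^+\cap M_K$. By Lemma 3.3 the two morphisms combine, and hence $\psi(z')$ holds.

By compactness, $z$ satisfies a single Diophantine formula over $B\cap M_K$ that implies $\psi$. There are countably many such formulas. By saturation, finitely many of them cover all the tuples $z$ in question, and we take their disjunction. ∎

**Theorem 5.2.** *Let $D$ be closed. A finite conjunction of equations over $D$ and negations of Diophantine formulas that has a solution in $M$ has a solution in $D$.*

*Proof.* Carry the negated formulas through the proof of Theorem 3.5, allowing them arbitrary parameters. They amount to a single condition $\neg\psi(z)$. Every step of that proof is a change of variables, except the choice of a shortest solution.

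At that step, apply Lemma 5.1 to the closed group $M$, to obtain $\psi'$ over $M_{\lesssim\lambda}$. The given solution satisfies $\neg\psi'$. Choose a shortest solution $z$ of the equations subject to $\neg\psi'$. Suppose that its scale is $\mu\gg\lambda$, and let $z'$ be given by Lemma 3.4. If $\psi'(z')$ held, it would have witnesses in $M_{\lesssim\mu}$, by Theorem 3.5. The morphism of Lemma 3.4 would then give $\psi'(z)$. So $z'$ satisfies $\neg\psi'$, contradicting minimality.

Hence $|z|\lesssim\lambda$. Therefore $z$ satisfies $\neg\psi$, and the proof continues as before. ∎

## §6. Approximation in a Complete Subgroup

Let $x,y\in P$ have the same infinite scale, and measure distances in $T_{|x|}$. An overlap of $[o,xo]$ and $[o,yo]$ along an arc has a *position* in $\mathbb R^4$, given by the distances from $o$ of the endpoints of the two matched arcs. By saturation, the set of positions is closed among the quadruples that describe arcs of positive length.

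**Definition 6.1.** The *metric conditions* of $(x,y)$ are the following first order conditions on unknowns $x'\in xM_V$ and $y'\in yM_V$. They have $|x|$ and $|y|$ as parameters.

1. For rational $\epsilon>0$: the ratios $|x'|/|x|$ and $|y'|/|y|$ are within $\epsilon$ of $1$.
2. For a closed rational box of quadruples that describe arcs of positive length, and that contains no position of an overlap of $(x,y)$: no element of $P$ matches subsegments of $[o,x'o]$ and $[o,y'o]$ in a position from that box. Here matching is up to a fixed large multiple of the hyperbolicity constant.

If all these conditions hold, every overlap of $(x',y')$ has the position of an overlap of $(x,y)$. Conversely, finitely many of them hold as soon as the lengths, and the positions of the overlaps of $(x',y')$, are close enough to those of $(x,y)$.

**Theorem 6.2.** *Let $D$ be complete and let $K$ be a cut. Let a tuple $y$ from $M$ satisfy a finite conjunction $\theta$ of equations and negations of Diophantine formulas over $D_K=D\cap M_K$. Choose finitely many metric conditions for entries of $y$ that lie in $M_K$. Then $\theta$ and these conditions have a common solution in $D_K$.*

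*Proof.* We use induction on the number of pairs (level, scale) that occur in the metric conditions. If there are none, apply Theorem 5.2. Otherwise let $(V,\lambda)$ be the largest pair.

*Step 1: removing the larger scales.* Apply Theorem 5.2, with the entries in the metric conditions held fixed. We may then assume that $y$ lies in $\langle D_K,M_{\lesssim\lambda}\rangle$. Write it as a word in $D_K$ and a tuple from $M_{\lesssim\lambda}$. By Lemmas 3.3 and 5.1, we can replace $\theta$ by conditions over $D_{\lesssim\lambda}$ on an enlargement of this tuple. So we may assume that $M_K=M_{\lesssim\lambda}$.

Split the equations. We obtain unknowns $z$ in $P_\lambda$ and unknowns $v$ in $M_{\ll\lambda}$. The metric conditions of scale $(V,\lambda)$ concern $z$, and the others concern $v$. The equations that involve $z$ have coefficients in $D\cap P_\lambda$, or in $P^0_\lambda$ and given by words in $v$.

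*Step 2: the smaller scales.* Add predicates for $D_{\lesssim\lambda}$ and $D_{\ll\lambda}$ to $\mathbb M$. By induction and compactness, there is a morphism $\phi:M\to M'$ with the following properties.

- It fixes $D_{\ll\lambda}$, and takes its values in the predicate $D_{\ll\lambda}$.
- It preserves negations of Diophantine formulas over $D_{\ll\lambda}$.
- The tuple $\phi(v)$ satisfies the metric conditions of $v$.

In particular, $\phi$ is injective, preserves the property of being pseudo-Anosov, and sends all of $P$ to elements of length $\ll\lambda$. By Lemma 5.1, its restriction to $M_{\ll\lambda}$ also preserves negations of Diophantine formulas over $D_{\lesssim\lambda}$. Therefore, for any elementary extension $M''$ of $M'$, there is a morphism
$$r:M''\to M''',\qquad r\phi=\mathrm{id}\text{ on }M_{\ll\lambda},\qquad r=\mathrm{id}\text{ on }D_{\lesssim\lambda}.\tag{6.1}$$

*Step 3: a model for the scale $\lambda$.* Let $Y_0$ be the closure of $T_\lambda(D)$. A periodic line or a surface tree that meets $Y_0$ in an arc lies in it, by (C1) and indecomposability. So the translates of $Y_0$, together with the periodic lines and surface trees that lie in none of them, form a family of pieces. Proposition 2.5 gives lifts $\hat z$ that satisfy the equations with unchanged coefficients, and whose lengths are within $\delta$ of those of $z$.

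If a point of $Y_0$ is fixed by an element of $D^V\setminus N$, then it lies in $D^Vo$, by Lemma 3.2 and (C1). At a point with stabilizer $N$, the frame $f$ is only required to commute with $N$. By density, $f=dX$ with $d\in D_V$ and $X$ arbitrarily short in $T_\lambda$. So we can replace such a frame by $dt$, where $t$ is a new letter, at an arbitrarily small cost in length.

Thus $\hat z$ lies in the subgroup $\hat H$ generated by $P^0_\lambda$, by $D\cap P_\lambda$, by the transitions of finitely many other pieces $Y_s$, and by finitely many letters. Its tree $\hat T$ is a union of *sheets*. These are copies of $T_\lambda(D)$, of the $Y_s$, and of the edges $[o,to]$, and they meet at points of $\hat Ho$.

*Step 4: realizing the sheets.* We define a homomorphism $h:\hat H\to M''$, where $M''$ is a non-principal ultrapower of $M'$ indexed by $n\in\mathbb N$. It equals $\phi$ on $P^0_\lambda$, and it is the identity on $D\cap P_\lambda$.

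For a line $Y_s$, which we take through $o$, write $Q_s=Q_s^0\times\mathbb R$ as in Lemma 3.4, and let $a$ be a generator. Use $\phi$ on $Q^0_s$. Map $\mathbb R$ to the divisible part of $\phi(a)^{\mathbb Z^*}$, preserving translation lengths in $T_\lambda$.

Send each letter $t$ to the ultralimit $\tau_t$ of words (2.2) of the length of $X_t$. Use pairwise non-conjugate standard lines for all $t$ and $n$.

For a surface tree $Y_s$, the lamination is a limit of distinct weighted two-sided simple closed geodesics $\gamma_n$. This is due to Thurston for orientable surfaces, and is [EGPS, Theorem 1.2] in general. (The exceptional surfaces of that theorem carry no arational lamination.) The weights tend to $0$. Let $S_n$ be the simplicial $Q_s$-tree dual to $\gamma_n$. For each frame $f$, choose vertices $v_f\in S_n$ that are fixed by the stabilizer of $fo$ and approximate $fo$ as $n\to\infty$.

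Assign to the oriented edges $e$ of $S_n$, equivariantly, elements $a_e\in M_V\setminus N$ of their stabilizers, with $a_{\bar e}=a_e^{-1}$. Choose $k$ so that $\phi(a_e)^k$ has the length of $e$ in $T_\lambda$. Let $\kappa(w)$ be the product of the $\phi(a_e)^k$ along the path from a base vertex $w_0$ to $w$. Put
$$\rho_n(q)=\kappa(qw_0)\phi(q),\qquad f_n=\kappa(v_f)\phi(f).$$
These data satisfy (2.1) relative to $\phi$. Distinct edges at a vertex give non-commuting elements $\phi(a_e)$. So $w\mapsto\kappa(w)o$ embeds $S_n$ isometrically, with its edges on periodic lines. We define $h$ on the transitions of $Y_s$ by the ultralimits $\rho$ and $f^\sharp$ of these data.

Each $Y_s$ now has an equivariant isometric copy $Y_s^\sharp$ in the tree of $M''$. Since $D$ contains its lines, all the values of $h$ lie in the predicate $D_{\lesssim\lambda}$.

*Claim.* The translates of the trees $Y_s^\sharp$ and $[o,\tau_to]$ form a family of pieces, with distinct orbits for distinct indices. None of them meets $T_\lambda(D)$ in an arc. The stabilizer of a surface tree $Y_s^\sharp$ is $\rho(Q_s)N''$, and that of $[o,\tau_to]$ is $N''$.

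Conjugacy of line groups is Diophantine, so $\phi$ creates no new conjugacies. Hence the lines used for different indices, or for different $n$, are not conjugate. For the same reason, a line $Y_s^\sharp$ is not a translate of the axis of a line of $D$. This excludes overlaps between different indices, and overlaps of lines with $T_\lambda(D)$.

Suppose that the approximating trees for a surface or a letter overlap a fixed segment of $T_\lambda(D)$ in length $\epsilon$, for infinitely many $n$. These overlaps lie on different periodic lines, so they have disjoint interiors. This is impossible.

Self-overlaps of $[o,\tau_to]$ were treated after (2.2). It remains to consider a self-overlap $g=(g_n)$ of a surface tree $Y_s^\sharp$. For almost all $n$, the element $g_n$ matches two adjacent edges of $S_n$ with two adjacent edges. After translation by the elements $\kappa(w)$, it conjugates the pair of line groups of $\phi(a_{e_1}),\phi(a_{e_2})$ to that of $\phi(a_{e_1'}),\phi(a_{e_2'})$. The existence of such a conjugator is Diophantine, so some $q_n$ does the same before $\phi$ is applied. This $q_n$ carries two axes in $Y_s$ to axes in $Y_s$, so $q_n\in Q_s$. A conjugator of two distinct lines is unique modulo $N'$. Hence $g_n\in\rho_n(q_n)N'$.

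Now $q_n$ matches arcs of definite length in two segments of $S_n$. These segments are represented by fixed compact geodesic arcs $\alpha,\alpha'$ in the universal cover of the surface. So a set of lifts of $\gamma_n$ of definite weight crosses both $\alpha$ and $q_n\alpha'$. If $q_n$ left every finite subset of $Q_s/N$, these lifts would converge to mutually asymptotic leaves, and the limit lamination would have an atom. So $q_n$ is constant modulo $N$ for almost all $n$, and the claim follows.

*Step 5: the metric conditions.* We first show that the equivariant map from $\hat T$ to the tree of $M''$ is an isometric embedding. Suppose that the images of two sheets at $o$ share an arc. By the claim, the sheets differ by some $u\in P^0_\lambda$, and we check that $u$ stabilizes the sheet.

- For a surface or an edge, the claim shows that $\phi(u)\in\phi(q)N''$, where $q$ stabilizes the sheet.
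- For a line, $\phi(u)$ commutes with $\phi(a)$.
- For $T_\lambda(D)$, apply Lemma 1.4(3). Either $\phi(u)\in D_{\ll\lambda}N''$, or $\phi(u)$ conjugates a line of $D_{\ll\lambda}$ to another one.

Each of these statements is Diophantine, so it holds for $u$. Hence the two sheets coincide, by (C1) in the last case.

Next, let $g$ be an overlap of the images of two segments of $\hat T$. Subdivide the common arc so that each part lies in one sheet on each side. If some part is not periodic, then $g\in h(\hat H)N''$, by the claim or by Lemma 1.4(3) and (C1).

Otherwise each part lies on a periodic line of $\hat T$, and the stabilizer of this line in $\hat H$ is transitive on it. Suppose that two consecutive parts lie on different lines, and move their common point to $o$ on both sides. Then $g$ conjugates one pair of lines to another. As in Step 4, $g\in\phi(P^0_\lambda)N''$. If all the parts lie on one line, the corresponding lines of $\hat T$ are conjugate, and transitivity gives an element of $\hat H$ that induces the same map on the arc.

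Thus every overlap of the entries of $h(\hat z)$ has the position of an overlap in $\hat T$. The map $\hat T\to T_\lambda$ is $1$-Lipschitz, and it shortens the segments of $\hat z$ by $O(\delta)$. So this position is within $O(\delta)$ of the position of an overlap of the entries of $z$. For small $\delta$, the tuple $h(\hat z)$ satisfies the given metric conditions.

*Step 6: the Diophantine conditions.* The tuple $(h(\hat z),\phi(v))$ satisfies the equations by construction. Apply Lemma 2.4 in $M''$ to the family of the claim, with the morphism $r$ of (6.1) and the following data.

- On a surface, send $\rho(q)n$ to $q\,r(n)$ for $n\in N''$, and send $f^\sharp$ to $f$.
- On a line, use $r$ on the pointwise stabilizer and $h^{-1}$ on the factor $\mathbb R$.
- On a segment, send the frame $\tau_t$ to $X_t$, and use $r$ on $N''$ and on the other frames.

These data satisfy (2.1), by (6.1). The elements of $D\cap P_\lambda$ and of $\phi(P_\lambda^0)$ cross no piece. So we obtain a morphism of $M''_{\lesssim\lambda}$ that fixes $D_{\lesssim\lambda}$ and sends $(h(\hat z),\phi(v))$ to $(z,v)$.

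A Diophantine formula over $D_{\lesssim\lambda}$ that is true of the first tuple has witnesses in $M''_{\lesssim\lambda}$, by Theorem 3.5. So it is true of $(z,v)$. Hence the first tuple satisfies $\theta$.

We have solved finitely many first order conditions in the predicate $D_{\lesssim\lambda}$ of an elementary extension. So they have a solution in $D_{\lesssim\lambda}$. ∎

## §7. Stability

**Theorem 7.1.** *Every complete subgroup of $M$ is an elementary subgroup.*

*Proof.* We show by induction on $r$ that a formula of quantifier rank at most $r$ has the same truth value in $M$ and in every complete subgroup containing its parameters. Let $D$ be complete, let $d$ be a tuple from $D$, and suppose that $M\models\varphi(d,y)$, where $\varphi$ has rank $r$. We must find such a $y$ in $D$.

Let $E$ be the intersection of $M$ with a countable elementary substructure of $\mathbb M$ that contains $d$ and $y$. Consider the following countable set $\Theta$ of conditions on unknowns $(e')_{e\in E}$:

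- all the Diophantine formulas, and negations of Diophantine formulas, that are true of $E$;
- all the metric conditions of pairs from $E$.

Let $E'$ be any solution of $\Theta$ in $M$. We check that $E'$ is admissible and dense.

The map $e\mapsto e'$ is a bijective morphism. It preserves finite lengths, and it preserves infinite lengths up to a factor infinitely close to $1$. So $E'$ is graded, and $T_\lambda(E')$ is equivariantly isometric to $T_\lambda(E)$. This gives density and (C2). Solvability of equations in $E'$ follows from the Diophantine conditions.

If an arc of $T_\lambda(E')$ is periodic, all its small translations are induced by overlaps. By the metric conditions the same holds for the corresponding arc of $T_\lambda(E)$. So that arc is periodic, and it is fixed by some $a\in E\setminus N$. Then $a'$ fixes the given arc. Conversely, periodic arcs of $T_\lambda(E)$ correspond to periodic arcs of $T_\lambda(E')$. An overlap along a non-periodic arc of $T_\lambda(E')$ has the position of an overlap $e\in E$, so it equals $e'$ modulo $N$. This proves (A2).

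The image of a reduced generator is not a finite proper power modulo $Tw$, by the Diophantine conditions. It is not an infinite power, since its axis is not periodic at its own scale. So it is a generator, and (A1) holds. Tightness is expressed by the lengths of $y$, $y^{-1}ay$ and $yay^{-1}$, so (A3) holds as well.

By Corollary 4.5(1), the map $E\to E'$ extends to an isomorphism between complete subgroups. By induction, $M\models\varphi(d',y')$. Since this holds for every solution of $\Theta$, saturation shows that a finite part of $\Theta$ implies $\varphi(d',y')$. By Theorem 6.2, this finite part, together with the equations $d'=d$, has a solution in $D$. ∎

**Theorem 7.2.** *Let $S$ be a connected orientable surface of genus $g$ with $p$ punctures, where $3g-3+p>0$. The first order theory of every pure subgroup of finite index in $\mathrm{Mod}(S)$ is stable.*

*Proof.* Suppose that a formula $\varphi(x,y)$ has the order property. By Ramsey's theorem and saturation, there is an indiscernible sequence $c_i=(a_i,b_i)$ as in situation (II) of section 4, such that $M\models\varphi(a_i,b_j)$ if and only if $i<j$.

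By Corollary 4.5(2), a complete subgroup $D$ has an automorphism that exchanges $c_1$ and $c_2$. So $\varphi(a_1,b_2)$ and $\varphi(a_2,b_1)$ are equivalent in $D$. By Theorem 7.1 they are equivalent in $M$, a contradiction. ∎

**Corollary 7.3.** *Pure braid groups are stable.*

*Proof.* For $n\ge3$, the pure braid group on $n$ strands is the direct product of $\mathbb Z$ and the group of mapping classes of the $(n+1)$-punctured sphere that fix the punctures. Both factors are stable, and a direct product of two stable groups is stable. For $n\le2$ the group is abelian. ∎

## References

[AM] N. Avni and C. Meiri, *On the model theory of higher rank arithmetic groups*, Duke Math. J. 172 (2023).

[BF] M. Bestvina and M. Feighn, *Stable actions of groups on real trees*, Invent. Math. 121 (1995).

[Bo] B. Bowditch, *Tight geodesics in the curve complex*, Invent. Math. 171 (2008).

[De] T. Delzant, *Décomposition d'un groupe en produit libre ou somme amalgamée*, J. Reine Angew. Math. 470 (1996).

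[DKN] V. Disarlo, T. Koberda and J. de la Nuez González, *The model theory of the curve graph*, arXiv:2008.10490.

[EGPS] V. Erlandsson, M. Gendulphe, I. Pasquinelli and J. Souto, *Mapping class group orbit closures for non-orientable surfaces*, Geom. Funct. Anal. 33 (2023).

[GH] D. Groves and M. Hull, *Homomorphisms to acylindrically hyperbolic groups I*, Trans. Amer. Math. Soc. 372 (2019).

[GLP] D. Gaboriau, G. Levitt and F. Paulin, *Pseudogroups of isometries of $\mathbb R$ and Rips' theorem on free actions on $\mathbb R$-trees*, Israel J. Math. 87 (1994).

[Gu] V. Guirardel, *Actions of finitely generated groups on $\mathbb R$-trees*, Ann. Inst. Fourier 58 (2008).

[Ho] C. Horbez, *The boundary of the outer space of a free product*, Israel J. Math. 221 (2017).

[HS] Y. Halevi and S. Shelah, *Model-theoretic tameness in finite extensions of groups*, arXiv:2605.14390.

[Iv] N. Ivanov, *Subgroups of Teichmüller Modular Groups*, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

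[KM] O. Kharlampovich and A. Myasnikov, *Elementary theory of free non-abelian groups*, J. Algebra 302 (2006).

[Ly] R. Lyndon, *Groups with parametric exponents*, Trans. Amer. Math. Soc. 96 (1960).

[Me] Yu. Merzlyakov, *Positive formulae on free groups*, Algebra i Logika 5 (1966).

[MM] H. Masur and Y. Minsky, *Geometry of the complex of curves I, II*, Invent. Math. 138 (1999); Geom. Funct. Anal. 10 (2000).

[RS] E. Rips and Z. Sela, *Structure and rigidity in hyperbolic groups I*, Geom. Funct. Anal. 4 (1994).

[Sc] P. Scott, *Subgroups of surface groups are almost geometric*, J. London Math. Soc. 17 (1978).

[Se1] Z. Sela, *Diophantine geometry over groups VIII: Stability*, Ann. of Math. 177 (2013).

[Se2] Z. Sela, *Diophantine geometry over groups X: The elementary theory of free products of groups*, arXiv:1012.0044.
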